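\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\W}{\mathcal W}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\intr}{\operatorname{int}}

\title{Convex complexes need not be collapsible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct non-collapsible linear subdivisions of the $d$-simplex for all $d\ge6$. This disproves a conjecture of Lickorish and answers a question of Hudson in the negative. We also decide Goodrick's conjecture in every dimension: all star-shaped complexes in $\R^d$ are collapsible if and only if $d\le2$, and all star-shaped $d$-balls in $\R^d$ are collapsible if and only if $d\le3$. On the other hand, every star-shaped complex is non-evasive after a single barycentric subdivision. This replaces the bound $d-2$ of Adiprasito and Benedetti by the optimal one.
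\end{abstract}

\section{Introduction}

A triangulated ball need not be collapsible. The examples of Bing and Goodrick \cite{Bing64,Goodrick} contain a complicated knot with very few edges, and such a knot cannot be drawn with straight segments. It is therefore natural to hope that straight triangulations of simple shapes do collapse. Chillingworth \cite{Chill} confirmed this for convex $3$-polytopes in 1967. Three questions ask how far his theorem extends.

\begin{conjecture}[{Lickorish, \cite[Problem 5.5(A)]{Kirby}}]
Every linear triangulation of a simplex is collapsible.
\end{conjecture}

\begin{conjecture}[{Goodrick, \cite[Problem 5.5(B)]{Kirby}}]
Every linear triangulation of a star-shaped polyhedron is collapsible.
\end{conjecture}

\begin{problem}[{Hudson, \cite[p.~44]{Hudson}}]
If a simplicial complex $C$ collapses onto $C'$, must every simplicial subdivision of $C$ collapse onto the induced subdivision of $C'$?
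\end{problem}

The strongest earlier results known to us are due to Adiprasito and Benedetti. In \cite{AB20} they obtain positive answers to the first and third questions after one derived subdivision, and to the second after $d-2$ derived subdivisions, where $d$ is the ambient dimension. In \cite{AB17} they prove that convex complexes are shellable after two derived subdivisions. We show that one subdivision suffices for Goodrick's conjecture too, and that in none of the three questions can it be omitted.

Our obstruction is of a familiar kind. In a collapsible complex, the topology of the complement of a subcomplex $L$ is bounded in terms of the number of faces of $L$; see Lickorish \cite{Lick}, Benedetti--Ziegler \cite{BZ} and, for recent results on links, Benedetti--Menara \cite{BM}. The new point is that such a bound can be violated by a \emph{straight} complex $L$. We start with twelve segments whose diagram, as seen from the origin, has a Fox coloring \cite{Fox} that vanishes at all endpoints. Many copies of this configuration can then share their endpoints while each keeps its own coloring. This yields more twisted cohomology classes than vertices, which refutes Goodrick's conjecture. For the convex case we thicken the segments into bundles of tubes and look at each tube from its own viewpoint. This yields more classes than edges.

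The twelve segments are the long sides of a well-known arrangement of six rectangles whose center sees no vertex; see \cite[Ch.~10]{ORourke} and \cite{Vig}. Our positive results build on the distance ordering used in \cite{AB20} and on Chillingworth's sweep.

\begin{main}\leavevmode
\begin{enumerate}
\item[\rm(1)] \emph{(Theorem~\ref{thm:sd})} The first derived subdivision of any star-shaped polytopal complex in $\R^d$ is non-evasive, and hence collapsible.
\item[\rm(2)] \emph{(Theorems~\ref{thm:ball3}, \ref{thm:ball4} and~\ref{thm:pinched})} Every star-shaped triangulated $3$-ball in $\R^3$ is collapsible. There are non-collapsible star-shaped simplicial complexes in $\R^3$, and non-collapsible star-shaped triangulated $d$-balls in $\R^d$ for all $d\ge4$.
\item[\rm(3)] \emph{(Theorem~\ref{thm:convex})} Every convex polytope of dimension $d\ge6$ has a non-collapsible linear triangulation.
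\end{enumerate}
\end{main}

We do not decide Lickorish's conjecture or Hudson's problem in dimensions $4$ and $5$.

\section{Preliminaries}

\subsection{Geometric complexes}

All complexes are finite and consist of convex polyhedra in some $\R^m$ that meet face to face. In particular, triangulations are linear. We write $|C|$ for the underlying space and $f_i(C)$ for the number of $i$-faces. The derived subdivision $\sd C$ is isomorphic to the order complex of the poset of nonempty faces. Every polytopal complex can be triangulated without new vertices. A set is \emph{star-shaped} if one of its points, a \emph{center}, is joined to all the others by segments inside the set.

The next lemma is due to Bing \cite[\S I.2]{Bing83}; see also \cite[Lemma 5.1]{AP}. Since Bing states it in dimension three, we include a proof.

\begin{lemma}[Bing]\label{lem:bing}
\emph{(a)} Every simplicial fan $K$ in $\R^m$ is an induced subfan of a complete simplicial fan.

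\emph{(b)} Every simplicial complex $K$ contained in a convex polytope $P$ is a subcomplex of a triangulation of $P$.
\end{lemma}

\begin{proof}
(a) We use induction on $m$. A subfan can always be made induced by stellar subdivisions at cones outside it, so only the extension is at issue.

Let $\Sigma$ be a simplicial fan containing $K$, and let $\sigma\ne0$ be a cone of $K$. The link of $\sigma$ in $\Sigma$ is a fan in $\R^m/\spn\sigma$, so it is an induced subfan of a complete simplicial fan $\Lambda$. Lift the old rays of $\Lambda$ to rays of $\Sigma$, and the new rays to rays close to a fixed ray in the relative interior of $\sigma$. Add to $\Sigma$ the joins of $\sigma$ with the lifted cones. These meet each other, and the cones of $\Sigma$ containing $\sigma$, in common faces, because their projections do.

Now let $\rho\in\Sigma$ not contain $\sigma$. The old rays of an added cone span a cone $\sigma'\supseteq\sigma$ of $\Sigma$. Some linear functional vanishes on $\sigma'\cap\rho$, is positive on the other rays of $\sigma'$, and is negative on the other rays of $\rho$. It is positive on the relative interior of $\sigma$, hence on the new rays. So the added cone meets $\rho$ in $\sigma'\cap\rho$, and we have again a fan.

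Doing this for every $\sigma$, we get a fan $\Sigma$ with $|K|\setminus0\subset\intr|\Sigma|$. Make $K$ induced in $\Sigma$, and let $A$ consist of the cones with no ray in $K$. Every cone of $\Sigma$ is a join $\sigma*\tau$ with $\sigma\in K$ and $\tau\in A$, and the frontier of $|\Sigma|$ lies in $|A|$. Take a complete simplicial fan $T$ containing a subdivision of $\Sigma$. Keep the cones of $T$ that miss $\intr|\Sigma|$, and replace each $\sigma*\tau$ by the joins of $\sigma$ with the cones of $T$ in $\tau$.

(b) Treat the faces $Q$ of $P$ by increasing dimension. The faces of $K$ in $Q$, together with the triangulation of $\partial Q$ already built, form a complex. Apply (a) to the cone over this complex and keep the cones over $Q$.
\end{proof}

Consequently, if $K$ lies in a compact polyhedron $X\subset\R^m$ and contains a triangulation of the frontier of $X$, then $K$ extends to a triangulation of $X$.

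\subsection{Collapsibility and non-evasiveness}

An \emph{elementary collapse} removes a pair of nonempty faces $\sigma\subsetneq\tau$, where $\tau$ is the only face strictly containing $\sigma$. A complex is \emph{collapsible} if elementary collapses reduce it to a vertex. It is \emph{non-evasive} if it is a point, or if some vertex has non-evasive link and non-evasive deletion. Cones are non-evasive, and non-evasive complexes are collapsible \cite{Welker}.

\begin{lemma}\label{lem:planar}
Let $K'\subset K$ be simplicial complexes embedded in the plane, with $H_i(K,K';\F_2)=0$ for $i=1,2$. Then $K$ collapses onto the union of $K'$ and a set of vertices.
\end{lemma}

\begin{proof}
If there are triangles outside $K'$, their sum is not a relative cycle, so one of them has a free edge outside $K'$. Remove all these triangles in this way. The remaining edges form a forest relative to $K'$, and we remove its leaves.
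\end{proof}

In particular, star-shaped complexes in $\R^2$ are collapsible.

Let $L$ be a subcomplex of a simplicial complex $C$, and let $V$ be a rank one local system on $|C|\setminus|L|$ over a field $\F$. A \emph{cochain} assigns to each oriented face $\sigma\notin L$ a section of $V$ over the open star of $\sigma$. It is regarded as zero on the faces of $L$. The usual coboundary $\delta$ defines groups $H^i(C,L;V)$. They satisfy a Morse inequality in the spirit of \cite{Forman}.

\begin{lemma}\label{lem:morse}
If $C$ is collapsible, then $\dim H^i(C,L;V)\le f_{i-1}(L)$ for all $i\ge1$.
\end{lemma}

\begin{proof}
Fix a collapse, and let $p_j$ count its pairs $(\sigma,\tau)$ with $\dim\sigma=j$ and $\sigma\notin L$. Listed in order of removal, these pairs index a triangular submatrix of $\delta^j$ with invertible diagonal. So $\operatorname{rank}\delta^j\ge p_j$, and
\[\dim H^i(C,L;V)\le f_i(C)-f_i(L)-p_i-p_{i-1}.\]
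The right side counts the $i$-faces outside $L$ that are paired with an $(i-1)$-face of $L$.
\end{proof}

\subsection{Colored walls}

We produce cohomology classes by a version of Fox's coloring rule. Let $\F$ have odd characteristic, let $I$ be a finite set, and let $\mathbf 1_\alpha$, $\alpha\in I$, be the standard basis of $\F^I$.

\begin{definition}
A \emph{wall system} $\W$ in an open set $O\subset\R^m$ is a finite family of $(m-1)$-dimensional convex polyhedra, the \emph{walls}, each cut into pieces that carry \emph{colors} in $\F^I$. Near each point of $O$ that lies on a wall, one of the following must hold.
\begin{enumerate}
\item[(W1)] There is only one wall, and it has only one color.
\item[(W2)] There are two walls, in distinct hyperplanes. The point is in the relative interior of one of them, the \emph{wide} wall, which has a single color $c$. The other, \emph{narrow} wall passes through it and has colors $a$ and $b$ on its two sides, with $a+b=2c$.
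\item[(W3)] All walls present have color $0$, and they meet only in their relative boundaries.
\end{enumerate}
We write $\partial\W$ for the union of the relative boundaries of the walls. We write $V_\W$ for the local system on $O\setminus\partial\W$ whose sections are the $\F$-valued functions that are locally constant off the walls and change sign across each wall.
\end{definition}

\begin{lemma}\label{lem:walls}
Let $K$ be a simplicial complex in $O$. Let $L$ be a subcomplex that consists of $|K|\cap\partial\W$ and of some isolated vertices lying on no wall. Suppose that for each $\alpha\in I$ there is an edge $e_\alpha$ of $K$ that joins two of these isolated vertices and meets the walls just once, transversally, at a point of type \emph{(W1)} whose color is a nonzero multiple of $\mathbf1_\alpha$.

Then there are $1$-cocycles $\zeta_\alpha$ of $(K,L;V_\W)$ with $\zeta_\alpha(e_\beta)\neq0$ if and only if $\alpha=\beta$. In particular, $\dim H^1(K,L;V_\W)\ge|I|$.
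\end{lemma}

\begin{proof}
Consider the $\F^I$-valued functions that are locally constant off the walls and jump by $u\mapsto2c-u$ across a piece of color $c$. They form a locally constant sheaf $\mathcal E$ on $O\setminus\partial\W$. Indeed, the only condition to check is at (W2), where it reads $2c-(2a-u)=2b-(2c-u)$. The difference of two sections of $\mathcal E$ is a section of $V_\W\otimes\F^I$.

Near $|L|$ there is a distinguished section $\psi$ of $\mathcal E$. Near $\partial\W$ it equals the color of the adjacent piece; at (W2) this means $a$ on one side of the wide wall and $b$ on the other. Near the isolated vertices it equals $0$.

For each vertex $x$ of $K$, choose a section $\psi_x$ of $\mathcal E$ over the open star of $x$ minus $|L|$. If $x\notin L$, this set is contractible and we choose any section. If $x\in L$, we extend $\psi$ along the segments issuing from $x$. Then $\psi_x=\psi$ near every point of $|L|$ in the open star, because the segment from $x$ to that point lies in $|L|$.

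Put $\zeta(xy)=\psi_y-\psi_x$ for edges $xy\notin L$. If a triangle outside $L$ has an edge $xy\in L$, then $\psi_x=\psi_y$ on its open star, since both equal $\psi$ near the midpoint of $xy$. Hence $\delta\zeta=0$. If $e_\beta$ crosses a piece of color $c$, then $\zeta(e_\beta)=\pm2c$. So the coordinates $\zeta_\alpha$ of $\zeta$ are as required. They are independent in cohomology, since coboundaries vanish on edges with both ends in $L$.
\end{proof}

\section{Non-evasiveness of star-shaped complexes}

The gain over \cite{AB20} comes from allowing unbounded cells. With them, the induction on the dimension needs no further subdivision.

\begin{theorem}\label{thm:sd}
Let $C$ be a complex of convex polyhedra in $\R^d$, possibly unbounded, such that $|C|$ is star-shaped. Then the order complex of the poset of nonempty cells of $C$ is non-evasive.
\end{theorem}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Let $0$ be a center. For a cell $\sigma$, let $x_\sigma$ be its point nearest to $0$, and let $c(\sigma)$ be the face containing $x_\sigma$ in its relative interior. List the cells with $c(\tau)=\tau$ as $\tau_0,\dots,\tau_r$, so that $|x_{\tau_i}|$ is weakly increasing. Put
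\[P_i=\{\sigma: c(\sigma)\in\{\tau_0,\dots,\tau_i\}\}.\]
Then $P_r$ is the whole poset. The poset $P_0$ has the least element $\tau_0$, so its order complex is a cone. It suffices to pass from $P_i$ to $P_{i-1}$ by deleting elements with non-evasive links. Write $\tau=\tau_i$ and $x=x_\tau\neq0$.

Suppose that $c(\sigma)=\tau$ and that $\rho\in P_i$ is a face of $\sigma$. Then $|x|\le|x_\rho|\le|x|$. Nearest points are unique, so $x_\rho=x$ and $c(\rho)=\tau$. Delete the cells $\sigma\ne\tau$ with $c(\sigma)=\tau$ by increasing dimension. When $\sigma$ is deleted, its only remaining proper face is $\tau$, so its link is a cone with apex $\tau$.

It remains to delete $\tau$. Its link is now the order complex of the cells $\sigma\supset\tau$ with $|x_\sigma|<|x|$. Put $p=-x$. These are the cells whose tangent cone at $x$ meets the half-space $\langle\cdot,p\rangle>0$. Intersect the tangent cones of all cells containing $x$ with the hyperplane $\langle\cdot,p\rangle=\langle p,p\rangle$. We get a polyhedral complex $C'$ of ambient dimension $d-1$, whose nonempty cells form exactly the poset in question.

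If $x+\epsilon u\in|C|$, then $(1-t)(x+\epsilon u)=x+(1-t)\epsilon u+tp$ lies in $|C|$ for $0\le t\le 1$. So the tangent cone of $|C|$ at $x$ is closed under adding $p$, and $|C'|$ is star-shaped with center $p$. By induction the link of $\tau$ is non-evasive.
\end{proof}

For $3$-balls no subdivision is needed.

\begin{theorem}\label{thm:ball3}
Every star-shaped triangulated $3$-ball $C$ in $\R^3$ is collapsible.
\end{theorem}

\begin{proof}
Let $0$ be a center and let $\ell$ be a generic linear functional. We view the link of a vertex $w$ as a subset $D_w$ of the sphere of directions $S^2$; it is a disk or all of $S^2$. If $0$ is a boundary vertex, we choose $\ell$ to be positive on some direction outside $D_0$.

Let $H\subset S^2$ be the open hemisphere $\ell<0$. Let $K_w$ be the subcomplex of $\Lk(w,C)$ induced by the neighbors below $w$. Put $K_w'=K_w\cap\Lk(w,\partial C)$ if $\ell(w)<0$, and $K_w'=\emptyset$ otherwise. The pair $(K_w,K'_w)$ is a deformation retract of $(D_w\cap H,\partial D_w\cap H)$ in the first case, and of $(D_w\cap H,\emptyset)$ in the second. We claim that it satisfies the hypothesis of Lemma~\ref{lem:planar}. As in the previous proof, the tangent cone of $|C|$ at $w$ is closed under adding $-w$.
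\begin{itemize}
\item If $\ell(w)>0$, then $D_w\cap H$ is star-shaped about the direction $-w$, hence contractible.
\item If $w=0$, then the complement of $D_0\cap H$ in $S^2$ is connected by the choice of $\ell$. So $D_0\cap H$ has no homology in positive degrees.
\item If $\ell(w)<0$, then by excision the pair has the homology of $(H,H\setminus\intr D_w)$. The set $H\setminus\intr D_w$ is empty or star-shaped about the direction $w$. So this homology vanishes in positive degrees.
\end{itemize}

Let $A$ be the subcomplex of $\partial C$ induced by the vertices with $\ell<0$. Go through the vertices $w$ from the top down. For each, perform the collapses of $K_w$ given by Lemma~\ref{lem:planar}, joined with $w$. They are legal, since the surviving faces with a higher top vertex are vertices, edges or faces of $A$. In the end only $A$ and a graph remain.

The top vertex of $C$ lies in $\partial C$ but not in $A$. So $A$ is a proper subcomplex of a $2$-sphere, and it collapses onto a graph. Hence $C$ collapses onto a contractible graph, that is, a tree.
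\end{proof}

\section{Non-collapsibility of star-shaped complexes}

\subsection{A graph with many colorings}\label{ssc:graph}

Put $\varphi(x)=(x_1+x_2+x_3)/10$ on $\R^3$. Consider three families of four lines each,
\[(t,\pm1,\pm2),\qquad(\pm2,t,\pm1),\qquad(\pm1,\pm2,t),\qquad t\in\R.\]
Their intersections with the slab $|\varphi|\le1$ are the twelve \emph{long} segments. Each contains the range $|t|\le7$. The \emph{probe} is the segment $\{(0,t,4):1\le t\le3\}$. Let $\Gamma_0$ be the union of these thirteen disjoint segments.

A \emph{crossing} is a pair of distinct points of $\Gamma_0$ on the same ray from $0$. Comparing coordinates shows that every crossing has the form $x,2x$, and that the complete list is as follows.
\begin{itemize}
\item Each long segment passes behind another one at its points $t=\pm4$, the point in front having $t=\pm\frac12$. The first family passes behind the second, the second behind the third, and the third behind the first.
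\item The probe passes behind the point $(0,1,2)$.
\end{itemize}
No ray meets $\Gamma_0$ three times. The long segments form a centrally symmetric set, and a line through $0$ and an endpoint meets $\Gamma_0$ only in endpoints.

We color the long segments over $\F_7$. The parts $|t|>4$ get color $0$. The parts $|t|<4$ get the colors $4,2,1$ in the first, second and third family, respectively. Fox's rule holds at every crossing of long segments, because
\begin{equation}\label{eq:fox}
0+4=2\cdot2,\qquad0+2=2\cdot1,\qquad0+1=2\cdot4\qquad\text{in }\F_7.
\end{equation}

\begin{lemma}\label{lem:copies}
Let $m\ge4$, $N\ge1$ and $I=\{1,\dots,N\}^{26}$. There are injective linear maps $g_\alpha:\R^3\to\R^m$, $\alpha\in I$, with the following properties.
\begin{enumerate}
\item[\rm(i)] The endpoints of $\Gamma_0$ have at most $26N^{25}$ images in total.
\item[\rm(ii)] If $\alpha\ne\beta$ and $g_\alpha(x)=\lambda g_\beta(x')$ with $x,x'\in\Gamma_0$ and $\lambda>0$, then $\lambda=1$ and $x=x'$ is an endpoint.
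\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_1,\dots,w_{26}$ be the endpoints, and let $q_j:\R^3\to\R^2$ be linear with kernel $\R w_j$. For generic linear maps $M_{j,i}:\R^2\to\R^m$, put
\[g_\alpha=\sum_{j=1}^{26} M_{j,\alpha_j}\,q_j.\]
These maps are injective. The point $g_\alpha(w_j)$ does not depend on $\alpha_j$, which gives (i).

Fix $\alpha\neq\beta$ and $(x,x',\lambda)$, and view $g_\alpha(x)-\lambda g_\beta(x')$ as a linear function of the $M_{j,i}$. It is either surjective onto $\R^m$ or zero. The triples $(x,x',\lambda)$ form a $3$-dimensional semialgebraic set, and $m>3$. So for generic $M_{j,i}$, equality occurs only for triples where this function is zero. For such a triple $q_j(x-\lambda x')=0$ for all $j$, so $x=\lambda x'$. Moreover $q_j(x)=0$ whenever $\alpha_j\ne\beta_j$. So $x$ is an endpoint, and hence $x'=x$.
\end{proof}

The union $\Gamma$ of the copies $g_\alpha(\Gamma_0)$ is a straight graph with $13N^{26}$ edges and at most $26N^{25}$ vertices. We color the copy $\alpha$ by the colors above times $\mathbf1_\alpha\in\F_7^I$.

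Fix a generic linear subspace $\Phi\subset\R^m$ of dimension $m-3$. Call two edges $e,e'$ of $\Gamma$, possibly equal, \emph{flat} if $\dim\spn(e\cup e')\le3$, and \emph{skew} otherwise. Edges in the same copy, or with a common vertex, are flat. Let $x\in e$, $x'\in e'$ and $\lambda,\lambda'\ge0$. We shall use two facts.
\begin{enumerate}
\item[(F)] For a flat pair, $\spn(e\cup e')\cap\Phi=0$. So if $\lambda x+y=\lambda'x'+y'$ with $y,y'\in\Phi$, then $y=y'$ and $\lambda x=\lambda'x'$. In that case either $\lambda=\lambda'=0$, or $(\lambda,x)=(\lambda',x')$, or $x,x'$ form a crossing within one copy.
\item[(S)] For a skew pair, $\spn(e\cup e')\cap\Phi$ is a line, and $|\lambda x-\lambda'x'|\ge\kappa(\lambda+\lambda')$ for a constant $\kappa>0$ depending only on $\Gamma$.
\end{enumerate}

\subsection{Goodrick's conjecture}

\begin{theorem}\label{thm:ball4}
For every $d\ge4$ there is a star-shaped triangulated $d$-ball in $\R^d$ that is not collapsible.
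\end{theorem}

\begin{proof}
First let $d=m=4$ and $N>52$. Write $\Phi=\R n$ with $|n|<\kappa$. For each long edge $e$ put
\[Q_e=e+[-n,n],\qquad W_e=\{\lambda z:z\in Q_e,\ \lambda\ge1\},\]
and give the point $\lambda(x+y)$ of $W_e$ the color of $x\in e$.

\emph{The walls.} By (S), the walls of a skew pair are disjoint. By (F), two other walls meet only over a common vertex, where (W3) holds, or over a crossing $x\in e$, $2x\in e'$. In the latter case, the part of $W_{e'}$ over $2x$ consists of the points $2\lambda(x+y/2)$ with $\lambda\geq1$ and $y\in[-n,n]$. These lie in the relative interior of $W_e$, so (W2) holds by \eqref{eq:fox}. Thus the $W_e$ form a wall system $\W$ in $\R^4$. In the same way, the probe of the copy $\alpha$ meets the walls exactly once, at a point of color $4\cdot\mathbf1_\alpha$.

Let $L$ consist of the parallelograms $Q_e$, each divided by a diagonal, and of the endpoints of the probes. Let $G$ be the graph formed by the boundaries $\partial Q_e$ and the probes. Then
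\begin{equation}\label{eq:behind}
z\in G\ \text{ and }\ \lambda>1\quad\Longrightarrow\quad\lambda z\notin|L|\cup G.
\end{equation}
Indeed, by (F) and (S) a violation would come from a crossing with $z$ in front. Then $z=x\pm n$, and the $\Phi$-component of $\lambda z$ is longer than $n$.

\emph{The ball.} By \eqref{eq:behind}, the cones over the faces of $G$ form a simplicial fan. By Lemma~\ref{lem:bing} it is an induced subfan of a complete simplicial fan $\Sigma$. Take the vertices of $G$ as generators of their rays, and choose any generators for the other rays. Let $a$ be the function that is linear on the cones of $\Sigma$, equals $1$ at the vertices of $G$, and vanishes at the other generators. Define $b$ in the same way with $0$ and $1$ exchanged. Then $b$ vanishes exactly on the cone over $G$. For small $\eta>0$ put
\[\gamma=\max\{a-b/\eta,\ \eta(a+b)\},\qquad X=\{\gamma\le1\}.\]
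The function $\gamma$ is piecewise linear, positively homogeneous, and positive off the origin. So $X$ is a star-shaped $4$-ball. Its boundary is a polytopal complex containing $G$ as a subcomplex.

We claim that $|L|\setminus G\subset\intr X$. For small $\eta$ we have $\eta(a+b)<1$ on $|L|$. Cut the faces of $L$ into polytopes by the cones of $\Sigma$. At a vertex of such a polytope with $b>0$, we have $a-b/\eta<1$ for small $\eta$. At a vertex with $b=0$, we have $a\le1$ by \eqref{eq:behind}. So $a-b/\eta\le1$ on $|L|$, with equality only where $b=0$ and $a=1$, that is, on $G$. This proves the claim.

Triangulate $\partial X$ without new vertices. Together with $L$ this gives a simplicial complex, which extends to a triangulation $C$ of $X$. Since $\partial Q_e\subset\partial X$, the set $X\cap\partial\W$ is the union of the $Q_e$. So Lemma~\ref{lem:walls} applies, with the probes as the edges $e_\alpha$, and gives
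\[\dim H^1(C,L;V_\W)\ge N^{26}>52N^{25}\ge f_0(L).\]
By Lemma~\ref{lem:morse}, $C$ is not collapsible.

For $d>4$, take $N>52(d-3)$ and multiply $C$ by a $(d-4)$-simplex $\Delta$. Triangulate the product without new vertices. Use the walls $W_e\times\R^{d-4}$, and place the probes over one vertex of $\Delta$. The same argument applies, with $f_0(L)$ multiplied by at most $d-3$.
\end{proof}

\begin{cor}
There is a complete simplicial fan in $\R^4$ that is not shellable.
\end{cor}

\begin{proof}
Take the fan over the triangulated sphere $K=\partial X$ above. The full cones over the $Q_e$ form a wall system $\W'$ in $\R^4\setminus0$. Let $L'$ consist of the $\partial Q_e$ and the endpoints of the probes. Lemma~\ref{lem:walls} gives $\dim H^1(K,L';V_{\W'})>f_0(L')$. Removing a facet of $K$ does not change this group. But a shellable sphere minus its last facet is collapsible, which contradicts Lemma~\ref{lem:morse}.
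\end{proof}

In $\R^3$ a counterexample cannot be a ball, but it can be pinched at its center.

\begin{theorem}\label{thm:pinched}
There is a star-shaped simplicial complex in $\R^3$ that is not collapsible.
\end{theorem}

\begin{proof}
\emph{A planar pattern.} Let $p_i$, $i\in\mathbb Z/6$, be the vertices of a regular hexagon centered at $0\in\R^2$, so that $p_{i-1}+p_{i+1}=p_i$. Let $R_i$ be the ray through $p_i$. Let $e_i$ be the segment from $3p_{i-1}$ to $6p_{i+1}$, slightly prolonged at both ends. It meets the rays in $3p_{i-1}$, $2p_i$ and $6p_{i+1}$. Between the first and last of these points it crosses $e_{i-1}$ and $e_{i+1}$, and it meets no other $e_j$.

We color over $\F_3$. The segment $e_i$ has color $2$ between $R_{i-1}$ and $R_{i+1}$, and color $0$ elsewhere. The ray $R_i$ has color $0$ before it meets $e_i$, and color $1$ afterwards. We also assign widths: $h=1$ on $e_i$ for even $i$, $h=\frac{11}{10}$ on $e_i$ for odd $i$, and $h=2\lambda/5$ at the point $\lambda p_i$ of $R_i$. Thus $R_i$ is narrower than $e_i$, and $e_i$ is narrower than $R_{i\pm1}$, where they meet. The rule in (W2) holds at all three kinds of intersection:
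\[0+1=2\cdot2,\qquad0+2=2\cdot1,\qquad2+2=2\cdot2\qquad\text{in }\F_3.\]
Finally, add as a probe a short generic segment that crosses the part of $e_0$ of color $2$ and meets nothing else.

\emph{Copies.} The seven segments have endpoints $w_1,\dots,w_{14}$, none of them on a line $\R p_i$. Let $N=29$ and $I=\{1,\dots,N\}^{14}$. Define $g_\alpha=\sum_jM_{j,\alpha_j}q_j:\R^2\to\R^3$ as in Lemma~\ref{lem:copies}, where now $q_j:\R^2\to\R$ has kernel $\R w_j$. Since $q_j(p_i)\ne0$, the point $g_\beta(p_i)$ is not in the plane $g_\alpha(\R^2)$ when $\alpha\ne\beta$.

Replace each endpoint $g_\alpha(w_j)$ by $\rho_{j,\alpha}\,g_\alpha(w_j)$. Here the factors $\rho_{j,\alpha}$ are close to $1$, and they are generic subject to not depending on $\alpha_j$. Each copy stays in its plane and keeps its intersection pattern and its width inequalities. There are $14N^{13}$ endpoints in total.

Segments of different copies can meet only on the line common to the two planes, and each has at most one point on that line. If they have no common endpoint, rescaling both ends of one of them moves its point along the line, so by genericity they are disjoint. Hence different copies meet only at $0$ and in common endpoints. Multiply the colors of the copy $\alpha$ by $\mathbf1_\alpha$.

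\emph{The complex.} Choose a short generic vector $n$, and replace each point $x$ of a ray or of a segment $e_i$, in every copy, by $x+[-h(x)n,h(x)n]$. The segments become parallelograms, and the rays become planar wedges. These form a wall system $\W$ in $\R^3$, with (W3) holding at $0$ and over the common endpoints. Let $L$ consist of the boundaries of the parallelograms, the endpoints of the probes, and $0$.

From a large simplex, remove a thin open simplicial cone with apex $0$ around each boundary ray of each wedge. What remains is a star-shaped polyhedron $X$. If the cones are thin enough, the frontier of $X$ meets $L$ and the probes only in $0$. So $X$ has a triangulation $C$ containing $L$ and the probes. Lemma~\ref{lem:walls} gives
\[\dim H^1(C,L;V_\W)\ge N^{14}>28N^{13}+1\ge f_0(L),\]
and $C$ is not collapsible by Lemma~\ref{lem:morse}.
\end{proof}

\section{Non-collapsibility of convex complexes}

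For convex complexes we use Lemma~\ref{lem:morse} in degree two. Let $d\ge6$ and $k=d-3$. Take $\Gamma$ and $\Phi$ from Section~\ref{ssc:graph} with $m=d$, so that $\dim\Phi=k$. Define $s$ on $\Gamma$ by $s(g_\alpha(x))=1-\varphi(x)$. Each long edge has one endpoint with $s=2$ and one with $s=0$. Away from the latter endpoints, $s$ is positive.

Let $B$ be a triangulation of a $k$-simplex in $\Phi$ that has $0$ in its interior and whose boundary is not subdivided. Since $k\ge3$, the ratio $f_k(B)/f_0(B)$ can be made as large as we wish. For this it suffices to take a Schlegel diagram of a cyclic $(k+1)$-polytope with many vertices, whose number of facets grows at least quadratically \cite{Ziegler}.

For each facet $\Delta$ of $B$, choose a vertex $u_\Delta$ of $\Delta$ and a generic interior point $v_\Delta$ of $\Delta$. Genericity ensures that no difference $v_\Delta-v_{\Delta'}$, $\Delta\neq\Delta'$, lies on one of the lines in (S). Then scale $B$, together with these points, by a small factor $\epsilon>0$.

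For an edge $e$ of $\Gamma$ and $Q\subset\Phi$ put
\[e[Q]=\{x+s(x)y:\ x\in e,\ y\in Q\}.\]
If $e=ww'$ is long and $s(w')=0$, then $e[\Delta]$ is the simplex $w'*(w+2\Delta)$, and these simplices triangulate $e[B]$. The \emph{shadow} of a set $Z$ is $\{\lambda z:z\in Z,\ \lambda\ge1\}$. We define:
\begin{itemize}
\item for long $e$, the $(d-1)$-simplices $T_{e,\Delta}=v_\Delta*e[\Delta]$, and the shadow $S_e$ of $e[B]$;
\item for a probe $e$, the \emph{probe triangles} $T_{e,\Delta}=v_\Delta*e[u_\Delta]$.
\end{itemize}
Let $\widehat L$ consist of the following cells and their faces:
\begin{itemize}
\item the simplices of $v_\Delta*\partial e[\Delta]$, for long $e$ and all $\Delta$;
\item the shadows of the simplices of $\partial e[B]$, for long $e$;
\item the edges of the probe triangles.
\end{itemize}

\begin{lemma}\label{lem:tubes}
For small $\epsilon$ the following hold.
\begin{enumerate}
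\item[\rm(a)] The cells of $\widehat L$ and the probe triangles form a polyhedral complex.
\item[\rm(b)] The point $v_\Delta$ lies in no $S_e$, and in no $T_{e,\Delta'}$ with $\Delta'\ne\Delta$.
\item[\rm(c)] Fix $\Delta$. The infinite cones with apex $v_\Delta$ spanned by the $T_{e,\Delta}$, $e$ long, form a wall system $\W_\Delta$ in $\R^d\setminus\{v_\Delta\}$, with the colors inherited from $\Gamma$. If $e$ is the probe of the copy $\alpha$, then $e[u_\Delta]$ meets these walls exactly once, transversally, at a point of color $4\cdot\mathbf1_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point of $T_{e,\Delta}$ or $S_e$ has the form $\lambda x+y$ with $x\in e$, where $y$ lies in the \emph{fiber}
\[(1-\lambda)v_\Delta+\lambda s(x)\Delta\quad(0\le\lambda\le1),\qquad\text{respectively}\qquad\lambda s(x)B\quad(\lambda\ge1).\]
Suppose that two such points $\lambda x+y$ and $\lambda'x'+y'$, over edges $e$ and $e'$, coincide.

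\emph{Skew pairs.} By (S) we have $\kappa(\lambda+\lambda')\le|y-y'|=O(\epsilon)(1+\lambda+\lambda')$. So $\lambda+\lambda'=O(\epsilon)$, and the points lie in some $T_{e,\Delta}$ and $T_{e',\Delta'}$. Moreover,
\[y-y'=v_\Delta-v_{\Delta'}+O(\epsilon)(\lambda+\lambda').\]
If $\Delta=\Delta'$, this forces $\lambda=\lambda'=0$, and the common point is $v_\Delta$. If $\Delta\ne\Delta'$, then $v_\Delta-v_{\Delta'}$ is within $O(\epsilon^2)$ of the line $\spn(e\cup e')\cap\Phi$, which contains $y-y'$. This is impossible, because its distance from that line is a positive constant times $\epsilon$.

\emph{Flat pairs.} By (F), $y=y'$ and $\lambda x=\lambda'x'$. If $\lambda=\lambda'=0$, the common point is $v_\Delta=v_{\Delta'}$. Otherwise the number $h=1-\lambda+\lambda s(x)$ equals $1-\lambda'+\lambda's(x')$, because $\varphi$ is linear. In terms of $h$ the fibers are
\[F_\Delta(\lambda)=(1-\lambda)v_\Delta+(h-1+\lambda)\Delta,\qquad\text{respectively}\qquad F(\lambda)=(h-1+\lambda)B.\]
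For $\lambda<1$ we have $h>0$, and $F_\Delta(\lambda)$ is the image of $h\Delta$ under the homothety with center $hv_\Delta$ and ratio $(h-1+\lambda)/h<1$. So it lies in the interior of $h\Delta$. There are two cases.
\begin{itemize}
\item Let $(\lambda,x)=(\lambda',x')$. The faces of all the $e[\Delta]$, $e$ long, and the edges $e[u_\Delta]$, $e$ a probe, form a simplicial complex. For $\lambda\ge1$ the common point lies in this complex or in its shadow, over the same point of the complex for both cells. For $\lambda<1$ the facets $\Delta$ and $\Delta'$ must agree, and the point lies in the cone from $v_\Delta$ over a common face. So all these intersections are face to face.
\item Let $x,x'$ be a crossing, say $x'=2x$ and $\lambda=2\lambda'$. The fibers grow strictly with the parameter, since $v_\Delta$ is interior to $\Delta$ and $0$ is interior to $B$. If $\lambda\le1$, each $F_\Delta(\lambda')$ lies in the interior of $F_\Delta(\lambda)$ and misses the other fibers over $x$. If $\lambda>1$, all fibers over $x'$ lie in the interior of $F(\lambda)$. As $x$ is an interior point of a long edge, the part of $\widehat L$ over $x$ consists only of boundaries of fibers. So it misses all fibers over $x'$.
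\end{itemize}

This proves (a) and (b). For (c), note that the infinite cones intersect as the $T_{e,\Delta}$ do near $v_\Delta$. Over a common vertex of $\Gamma$ we get (W3). Over a crossing, the cone over the farther edge passes through the relative interior of the cone over the nearer one, and (W2) follows from \eqref{eq:fox}. The single crossing of the probe gives the last assertion.
\end{proof}

\subsection*{Lickorish's conjecture and Hudson's problem}

\begin{theorem}\label{thm:convex}
Every convex polytope $P$ of dimension $d\ge6$ has a triangulation that is not collapsible.
\end{theorem}

\begin{proof}
The parameters $N$ and $B$ will be chosen at the end. Translate and dilate $P$ so that its interior contains $0$ and all the $T_{e,\Delta}$. Intersect the cells of $\widehat L$ with $P$, and triangulate the result without new vertices. Call this complex $L$. By Lemmas~\ref{lem:tubes}(a) and~\ref{lem:bing}(b), some triangulation $C$ of $P$ contains $L$ and all the probe triangles.

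\emph{The edges of $L$.} Write $f_k=f_k(B)$ and $f_0=f_0(B)$. Every edge of $L$ is of one of the following kinds.
\begin{itemize}
\item Edges at some $v_\Delta$. There are at most $26N^{25}(k+1)f_k$ of them.
\item Edges of $w+2B$, for a vertex $w$ of $\Gamma$. There are at most $26N^{25}\binom{k+1}2f_k$ of them.
\item Edges $e[u]$, for an edge $e$ of $\Gamma$ and a vertex $u$ of $B$. There are at most $13N^{26}f_0$ of them.
\item Edges in a truncated shadow. As $\partial B$ is not subdivided, there are at most $26N^{25}f_k+12(k+1)N^{26}$ maximal shadows. The number of vertices of each truncated shadow is bounded in terms of $d$ and the number of facets of $P$.
\end{itemize}
Hence there is a constant $c$, depending only on $d$ and the number of facets of $P$, such that
\begin{equation}\label{eq:upper}
f_1(L)\le c\,(N^{25}f_k+N^{26}f_0).
\end{equation}

\emph{The local system.} Consider the mod $2$ chain $\sum T_{e,\Delta}+\sum S_e$, where $e$ runs over the long edges. The faces $e[\Delta]$ cancel against the bases of the $S_e$, so its boundary lies in $\widehat L$. Counting intersections of loops with this chain defines a rank one local system $V$ over $\F_7$ on $P\setminus|L|$, with monodromy $\pm1$. By Lemma~\ref{lem:tubes}(b), $V$ agrees with $V_{\W_\Delta}$ near $v_\Delta$.

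\emph{The cocycles.} Fix $\Delta$ and write $v=v_\Delta$. Let $K=\Lk(v,C)$, realized as the boundary of the star of $v$, and let $L_K=\{\sigma\in K:v*\sigma\in L\}$. Near $v$, the complex $L$ consists of $\partial\W_\Delta$ and the edges of the probe triangles. So $L_K$ consists of $|K|\cap\partial\W_\Delta$ and the endpoints of the segments $e[u_\Delta]$, $e$ a probe. These segments are edges of $K$. By Lemma~\ref{lem:tubes}(c), Lemma~\ref{lem:walls} applies and gives $1$-cocycles $\zeta_\alpha$ of $(K,L_K;V_{\W_\Delta})$.

Define a $2$-cochain $\zeta_{\alpha,\Delta}$ of $(C,L;V)$ by
\[\zeta_{\alpha,\Delta}(v*\sigma)=\zeta_\alpha(\sigma),\]
identifying sections along the rays from $v$, and by zero on the triangles that do not contain $v$. This is a cocycle. It is nonzero on the probe triangle of the copy $\alpha$ with apex $v_\Delta$, and zero on every other probe triangle. All edges of a probe triangle lie in $L$, so every coboundary vanishes on it. Therefore the classes of the $\zeta_{\alpha,\Delta}$ are independent, and
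\begin{equation}\label{eq:lower}
\dim H^2(C,L;V)\ge N^{26}f_k.
\end{equation}

Now choose $N>2c$, and choose $B$ with $f_k>2cf_0$. Then \eqref{eq:upper} and \eqref{eq:lower} give $\dim H^2(C,L;V)>f_1(L)$. By Lemma~\ref{lem:morse}, $C$ is not collapsible.
\end{proof}

\begin{cor}
In every dimension $d\ge6$, Lickorish's conjecture is false and Hudson's problem has a negative answer.
\end{cor}

\begin{proof}
The $d$-simplex collapses onto a vertex. Its subdivision given by Theorem~\ref{thm:convex} does not.
\end{proof}

The hypothesis $d\ge6$ is needed to make $f_k(B)/f_0(B)$ large. For $k\le2$ this ratio is bounded, so the argument does not reach dimensions $4$ and $5$.

\end{document}
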